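# Sharp stability thresholds in Sobolev and Lebesgue spaces for the Vlasov–Poisson–Fokker–Planck equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how the stability threshold of the Maxwellian depends on the regularity and integrability of the perturbation when the collision frequency $\nu$ is small. In dimensions $n\le3$, we prove Landau damping and exponential enhanced dissipation for perturbations of size $\nu^{\frac12-\frac s3}$ in weighted $H^{2s}_xH^s_v$, $0\le s<\frac12$, and of size $\nu^{\frac13}$ in weighted $H^1_xH^s_v$, $s>\frac12$. The case $s=0$ removes the logarithmic regularity from a theorem of Zhao and Zi. In dimension one, we prove damping at size $\nu^{\frac13+\frac1{3p}}$ in weighted $L^p$ for every $1\le p<\infty$, and at size $\nu^{\frac13}|\ln\nu|^{-3}$ in weighted $L^\infty$. For $s<\frac12$ and for $p<\infty$, these sizes are optimal up to a constant factor.

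## 1. Introduction

A weakly collisional electron plasma on a fixed neutralizing background is described by the Vlasov–Poisson–Fokker–Planck (VPFP) equations on $\mathbb T^n_x\times\mathbb R^n_v$, $n=1,2,3$:
$$\partial_tF+v\cdot\nabla_xF+E\cdot\nabla_vF=\nu LF,\qquad E=-\nabla_x(-\Delta_x)^{-1}\Big(\int F\,dv-1\Big).\tag{1.1}$$
Here $LF=\Delta_vF+\nabla_v\cdot(vF)$ and $0<\nu\ll1$. The Maxwellian $\mu=(2\pi)^{-n/2}e^{-|v|^2/2}$ is a steady state. Setting $F=\mu+g$, we obtain
$$\partial_tg+v\cdot\nabla_xg-\nu Lg+E\cdot\nabla_v(\mu+g)=0,\qquad E=-\nabla_x(-\Delta_x)^{-1}\int g\,dv.\tag{1.2}$$
Throughout, the datum $g_{\rm in}$ has integral zero.

Without collisions, Landau damping holds for analytic and Gevrey perturbations [12, 3], while BGK waves obstruct it at low regularity [9]. Collisions damp the $x$-dependent modes on the time scale $\nu^{-1/3}$. This gives stability at size $\nu^{1/3}$ in Sobolev spaces of high order, as proved by Bedrossian [1] for nonlinear Fokker–Planck collisions and by Chaturvedi, Luk and Nguyen [6] for Landau collisions. Gevrey versions are in [4, 10]. Recently, Zhao and Zi [16] and Luo [11] showed that echoes inflate high Sobolev norms once the size exceeds $\nu^{1/3}$ by a power of $|\ln\nu|$.

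Bedrossian [2] asked for sharp thresholds for data in $L^1\cap L^p$ or $L^1\cap L^\infty$ with velocity moments. The closest work to ours is that of Zhao and Zi [15], who treated $p=2$. They proved stability at size $\nu^{1/2}$ in weighted $L^2$, with a logarithm of $x$-regularity when $n=3$, and instability at size $\nu^{1/2-\delta}$. We treat the spaces between the exponents $\frac12$ and $\frac13$.

Write $\|f\|_{L^p_m}=\|\langle v\rangle^mf\|_{L^p_{x,v}}$ and $\|f\|_m=\|f\|_{L^2_m}$. Let $f_0$ be the $x$-average of $f$, and $f_{\ne}=f-f_0$.

**Theorem 1.1.** *Let $n=1,2,3$, let $m\ge3$ be an integer, and let $s\ge0$, $s\ne\frac12$, $s_*=\min\{s,\frac12\}$. There are $\epsilon_0,\nu_0,C>0$ such that if $0<\nu\le\nu_0$ and*
$$\|\langle v\rangle^mg_{\rm in}\|_{H^{2s_*}_xH^s_v}\le\epsilon_0\nu^{\frac12-\frac{s_*}3},\tag{1.3}$$
*then (1.2) has a global weak solution with $\sup_t\|g(t)\|_m\le C\|g_{\rm in}\|_m$ and*
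$$\|e^{\nu^{1/3}t}E\|_{L^2_tH^{4/3}_x}+\sup_{t\ge0}e^{\nu^{1/3}t}\|g_{\ne}(t)\|_m\le C\|g_{{\rm in},\ne}\|_m.\tag{1.4}$$
*For $s=\frac12$, the same holds with $\epsilon_0\nu^{1/3}|\ln\nu|^{-1/2}$ on the right of (1.3).*

The second result requires no derivatives. For $n=1$, every $L^1$ datum has a unique global mild solution (Section 5.1). Put
$$\|f\|_{X_p}=\|\langle v\rangle^7f\|_{L^p_vL^{\min\{p,2\}}_x}\le\|f\|_{L^p_7}.$$

**Theorem 1.2.** *Let $n=1$. There are absolute constants $\epsilon_0,\nu_0,C>0$ with the following property. Suppose that $0<\nu\le\nu_0$ and*
$$\|g_{\rm in}\|_{X_p}\le\begin{cases}\epsilon_0\,p^{-3}\nu^{\frac13+\frac1{3p}},&1\le p<\infty,\\ \epsilon_0\,\nu^{\frac13}|\ln\nu|^{-3},&p=\infty.\end{cases}$$

*(i) If $2\le p\le\infty$, then $\sup_t\|g(t)\|_5\le C\|g_{\rm in}\|_5$ and*
$$\|e^{\nu^{1/3}t}E\|_{L^2_tL^\infty_x}\le C\|g_{{\rm in},\ne}\|_5,\tag{1.5}$$
$$\|g_{\ne}(t)\|_5\le C\big(1+\nu^{-\frac12}\|g_{\rm in}\|_5\big)e^{-\nu^{1/3}t}\|g_{{\rm in},\ne}\|_5.\tag{1.6}$$
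*If also $p<\infty$, then $\|g(t)\|_{L^p_7}\le Cp^2\|g_{\rm in}\|_{L^p_7}$ for $t\le\nu^{-1}$.*

*(ii) If $1\le p<2$, then*
$$\|e^{\nu^{1/3}t}E\|_{L^2_tL^\infty_x}+\sup_{t\ge\nu^{-1/3}}e^{\nu^{1/3}t}\|g_{\ne}(t)\|_5\le C\nu^{\frac16-\frac1{3p}}\|g_{{\rm in},\ne}\|_{L^p_5}.\tag{1.7}$$

The third result shows that these sizes cannot be increased.

**Theorem 1.3.** *Let $n=1,2,3$ and $m\ge0$. There are $c,C>0$ such that, whenever $\Lambda\ge1$ and $w=\Lambda\nu^{1/3}\le c$, there is a smooth datum with $\mu+g_{\rm in}\ge0$,*
$$\|g_{\rm in}\|_{L^p_m}\le Cw^{1+\frac1p}\ \ (1\le p\le\infty),\qquad\|\langle v\rangle^mg_{\rm in}\|_{H^1_xH^s_v}\le Cw^{\frac32-s}\ \ (0\le s\le\tfrac12),$$
*and a global solution whose field depends only on $(t,x_1)$ and satisfies*
$$\|e^{-wt/4}E\|_{L^2_tL^\infty_x}\ge c\Lambda^{\frac52}\max_{1\le p\le2}\nu^{\frac16-\frac1{3p}}\|g_{{\rm in},\ne}\|_{L^p_m}>0.\tag{1.8}$$

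**Remark 1.4.** Whatever constant $C$ is prescribed in (1.4), (1.5) or (1.7), Theorem 1.3 violates the estimate at a fixed multiple of $\nu^{\frac12-\frac s3}$, respectively of $\nu^{\frac13+\frac1{3p}}$. The thresholds compare with earlier work as follows.

- **$L^2$, $n\le3$.** The exponent $\frac12$ is due to [15]. We remove the logarithm, replace polynomial decay by exponential decay, and obtain optimality up to a constant.
- **$0<s<\frac12$, $n\le3$.** The sharp exponent is $\frac12-\frac s3$.
- **$s>\frac12$, $n\le3$.** The exponent $\frac13$ needs one derivative in $x$ and just over half a derivative in $v$. The results of [1, 6] need many more, but also control high-order norms.
- **$L^p$, $n=1$.** The sharp exponent is $\frac13+\frac1{3p}$ for all $1\le p\le\infty$. This answers the question of [2] in dimension one.

**Remark 1.5.** Some questions remain open. For $n\ge2$ and $p\ne2$, we prove only the instability half of the $L^p$ threshold. For $p=\infty$, a factor $|\ln\nu|^3$ separates Theorems 1.2 and 1.3. We make no optimality claim for $s>\frac12$ and no uniqueness claim for $n\ge2$. In the smaller space of [15], that paper also gives uniqueness, an $H^{3/2}_x$ bound for $E$, and a gain of regularity, which we do not reprove.

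### 1.1. Notation

The torus has period $2\pi$ and carries the normalized measure. We write $f_k$ for Fourier coefficients in $x$ and $\hat f(\eta)=\int e^{-i\eta\cdot v}f\,dv$. The space $H^\sigma_m$ has the norm $\|\langle\nabla_x\rangle^\sigma f\|_m$. We set
$$\rho[f]=\int f_{\ne}\,dv,\qquad E[f]=-\nabla_x(-\Delta_x)^{-1}\rho[f],$$
$$\gamma=\nu^{\frac13},\quad T=\gamma^{-1},\quad T_k=T|k|^{-\frac23}\ \ (T_0=\infty),\quad t_\nu=\nu^{-1},\quad\theta(t)=\frac{1-e^{-\nu t}}\nu.$$
Let $\mathcal L=\partial_t+v\cdot\nabla_x-\nu L$. Its semigroup is $S(t)$, and $S_k(t)$ is the restriction to the mode $k$. Implicit constants never depend on $\nu$, $p$ or time, and $\nu$ is small.

For $n\le3$ we use $H^{4/3}\subset L^{18}$ and the following product rules in $x$, together with their duals:
$$L^{18}\cdot H^{\frac16}\subset L^2,\qquad H^{\frac76}\cdot H^{\frac13}\subset L^2,\qquad H^1\cdot H^1\subset L^2,\qquad H^{\frac53}\cdot H^{\frac13}\subset H^{\frac13}.$$

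## 2. Main idea

This section is only a guide to the proofs.

### 2.1. The critical scale and secondary instability

A bump of height and width $w$ in velocity can create an instability with growth rate $w$. Collisions erase the bump in time $w^2/\nu$, so the two effects balance at $w=\gamma$. Such a bump has size $\gamma^{3/2-s}$ in $H^s_v$ and $\gamma^{1+1/p}$ in $L^p$. Bumps of this shape were used in [9, 15]. We detect the instability with one test function, without constructing an eigenfunction.

### 2.2. Linear approximation and an $L^2$ remainder

For Sobolev data, we evolve the frequencies $\langle k\rangle^2|\eta|\lesssim T$ by the linearized equation. The rest of the datum has size $\nu^{1/2}$ in $L^2$, and we show that the interaction error has this size too. Splittings of this kind are familiar from the Couette problem; see for example [7]. We measure the density below the endpoint regularity $H^{1/2}_x$, which avoids the logarithm of [15].

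### 2.3. Frozen velocities and water bags

For $L^p$ data, the field is oscillatory and rough in time. We therefore localize it by phase velocity, in cells of width $\gamma$. This bounds the velocity change $W$ of each particle by about $\gamma$.

We then evaluate test functions at the true position and the *unforced* velocity, in the spirit of Zvonkin's transformation [17]. This replaces the rough term $E\,\partial_v$ by $W\partial_x$. To apply the same identity to the Maxwellian, we write it as a superposition of water bags [5].

## 3. Linear estimates

In this section $n\le3$ and $m\ge3$ is an integer.

### 3.1. Semigroup estimates

The method of characteristics gives, as in [1],
$$\widehat{S_k(t)f}(\eta)=\hat f(\eta_t)e^{-\mathsf q_k(t,\eta)},\qquad\eta_t=e^{-\nu t}\eta+k\theta(t),\qquad\mathsf q_k(t,\eta)=\nu\int_0^t|\eta_\tau|^2d\tau.\tag{3.1}$$
The function $\mathsf q_k$ is a nonnegative quadratic polynomial in $\eta$ with Hessian at most $1$. Also, $e^{\nu\tau}\eta_\tau$ is affine in $(e^{\nu\tau}-1)/\nu$. Hence
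$$|\partial_\eta^\alpha e^{-\mathsf q_k}|\lesssim e^{-\mathsf q_k/2},\qquad\mathsf q_k\gtrsim\nu t(|\eta|^2+|\eta_t|^2)+(t/T_k)^3\quad\text{for }t\le t_\nu.\tag{3.2}$$
Put $D_k(t)=e^{-\mathsf q_k(t,0)}$. Since $\mathsf q_k(t,0)\gtrsim|k|^2t/\nu$ for $t\ge t_\nu$, we have $D_k(t)\lesssim e^{-3t/T_k}$ for all $t$. The response of the Maxwellian to a mean-zero field is
$$\mathcal M[E](t)=-\int_0^tS(t-\tau)\big(E(\tau)\cdot\nabla_v\mu\big)d\tau.$$

**Lemma 3.1.** *For all $t>0$ and $k\in\mathbb Z^n$,*
$$\|S_k(t)f\|_m+\min\{1,\sqrt{\nu t}\}\big(\|\nabla_vS_k(t)f\|_m+\|S_k(t)\nabla_vf\|_m\big)\lesssim e^{-3t/T_k}\|f\|_m,\tag{3.3}$$
$$\|\nabla_vS(t)f\|_m\lesssim\|\nabla_vf\|_m+T\|f\|_{H^{1/3}_m}.\tag{3.4}$$
*For $k\neq0$,*
$$\|\mathcal M[E]_k(t)\|_m+\gamma|k|^{-\frac13}\|\nabla_v\mathcal M[E]_k(t)\|_m\lesssim|k|^{-\frac12}e^{-\gamma t}\|e^{\gamma\tau}E_k\|_{L^2(0,t)}.\tag{3.5}$$

*Proof.* We use $\|f\|_m\approx\|\hat f\|_{H^m}$. For $t\le t_\nu$, (3.3) follows from (3.1) and (3.2), with the factor $e^{-c(t/T_k)^3}$ on the right. If $k\ne0$, the constant at $t=t_\nu$ is at most $e^{-4t_\nu/T_k}$, and the semigroup property gives (3.3) for all $t$.

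If $k=0$ and $t\ge t_\nu$, then $\mathsf q_0\gtrsim|\eta|^2$. We bound the derivatives of $\hat f(e^{-\nu t}\eta)$ of order at most one in $L^\infty$, using $H^3\subset C^1$. We bound the higher derivatives in $L^2$, by scaling. Thus $S_0(t)$ is bounded, and the gradient bounds follow by factoring out $S_0(t_\nu)$.

For $t\le t_\nu$, (3.4) follows from $|\eta|\lesssim|\eta_t|+|k|t$ and $|k|te^{-\mathsf q_k/4}\lesssim T|k|^{1/3}$. For $t\geq t_\nu$ it follows from (3.3).

For $\tau\le t_\nu$, the $\eta$-derivatives of $\widehat{S_k(\tau)\nabla_v\mu}$ are $O(e^{-\gamma\tau}e^{-|\eta_\tau|^2/4})$. A $v$-gradient costs a further factor $T|k|^{1/3}$. The kernel $e^{-|\eta_\tau|^2/4}$ has integral $O(|k|^{-1})$ in $\tau\le t_\nu$ and $O(1)$ in $\eta$, so Schur's test gives (3.5) for this range. For $\tau\ge t_\nu$, use (3.3), Cauchy–Schwarz, and $\int_{t_\nu}^\infty e^{-4\tau/T_k}d\tau\lesssim|k|^{-1}$. ∎

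### 3.2. Estimates of the density

For a gradient field $E$, (3.1) gives $E[\mathcal M[E]]=K*E$. The convolution is in time, mode by mode, with
$$K_k(t)=-\theta(t)D_k(t)e^{-|k|^2\theta(t)^2/2}.$$

**Lemma 3.2.** *There are kernels $R_k$, supported in $t\ge0$, such that $(1-K*)^{-1}=1+R*$ and*
$$\|\langle t\rangle e^{\gamma t}K_k\|_{L^2}+\|\langle t\rangle e^{\gamma t}R_k\|_{L^2}\lesssim|k|^{-\frac32}.$$

*Proof.* We have $|e^{\gamma t}K_k|\lesssim te^{-|k|^2t^2/8}$ for $t\le t_\nu$, and $|e^{\gamma t}K_k|\lesssim te^{-\gamma t-c|k|^2/\nu^2}$ afterwards. This proves the bound on $K_k$. It also shows that $e^{\gamma t}K_k\to-te^{-|k|^2t^2/2}$ in $L^1$ as $\nu\to0$, uniformly in $k$. The Maxwellian satisfies the Penrose condition [13, 12]:
$$\inf_{k\ne0,\ \operatorname{Re}z\ge0}\Big|1+\int_0^\infty e^{-zt}te^{-|k|^2t^2/2}dt\Big|>0.$$
Hence the Laplace transform $\tilde K$ of $e^{\gamma t}K_k$ satisfies $|1-\tilde K|\gtrsim1$ for $\operatorname{Re}z\ge0$. By the Paley–Wiener theorem, $\tilde K/(1-\tilde K)$ is the transform of a causal kernel $e^{\gamma t}R_k$. On the imaginary axis, its $H^1$ norm is at most $C\|\tilde K\|_{H^1}$. ∎

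Given $\psi(t,x)$ with zero $x$-average, define
$$\Psi_k(t,v)=\int_0^\infty\psi_k(t+\tau)D_k(\tau)e^{i\theta(\tau)k\cdot v}d\tau.\tag{3.6}$$
Then $(\partial_t+v\cdot\nabla_x+\nu\Delta_v-\nu v\cdot\nabla_v)\Psi=-\psi$. If $\mathcal Lh=f+\nabla_v\cdot G$, it follows that
$$\int_0^\infty\!\!\int\rho[h]\psi=\iint h_{\rm in}\Psi(0)+\int_0^\infty\!\!\iint(f\Psi-G\cdot\nabla_v\Psi).\tag{3.7}$$
The first term in the next lemma is the usual space-time damping estimate [3, 15].

**Lemma 3.3.** *For such $h$ and any $\sigma\in\mathbb R$,*
$$\|e^{\gamma t}\rho[h]\|_{L^2H^\sigma}\lesssim\|h_{{\rm in},\ne}\|_{H^{\sigma-1/2}_m}+T^{\frac12}\|e^{\gamma t}f\|_{L^2H_m^{\sigma-1/2}}+\nu^{-\frac12}\|e^{\gamma t}G\|_{L^2H_m^{\sigma-1/2}}.$$
*The last term may be replaced by $T\|e^{\gamma t}G\|_{L^1H_m^{\sigma-1/6}}$. For $n=1$, no weight is needed.*

*Proof.* The function $\Psi_k$ depends on $v$ only through $y=k\cdot v/|k|$. Apply Plancherel's theorem in the variable $|k|\theta(\tau)$. For $d=0,1$, this gives
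$$e^{-2\gamma t}\int|\partial_y^d\Psi_k(t)|^2dy\lesssim\frac{(|k|T_k)^{2d}}{|k|}\int_0^\infty|e^{-\gamma(t+\tau)}\psi_k(t+\tau)|^2e^{-\tau/T_k}d\tau.$$
The weight $\langle v\rangle^{-2m}$ is integrable in the other velocity directions. Take the supremum or the integral in $t$, use $|k|T_k=T|k|^{1/3}$ and $|k|^2T_k^3=\nu^{-1}$, and insert the result in (3.7). ∎

### 3.3. Estimates of the distribution

**Proposition 3.4.** *There is $c_0>0$ with the following property. On an interval $[0,t_*)$, let $E\in L^2_{\rm loc}L^\infty_x$ satisfy $\mathcal E:=\|e^{\gamma t}E\|_{L^2L^{18}}\le c_0\gamma$, and let*
$$\mathcal Lh+E\cdot\nabla_vh=f^1+f^2+\nabla_v\cdot G.$$
*Put $\mathcal H=\sup_t\|h\|_m$ and*
$$\mathcal F=\|e^{\gamma t}f^1\|_{L^1L^2_m}+T^{\frac12}\|e^{\gamma t}f^2\|_{L^2L^2_m}+\nu^{-\frac12}\|e^{\gamma t}G\|_{L^2L^2_m}.$$
*Then*
$$\mathcal H\lesssim\|h_{\rm in}\|_m+\mathcal F,\qquad\sup_te^{\gamma t}\|h_{\ne}\|_m\lesssim B:=\|h_{{\rm in},\ne}\|_m+\mathcal F+\nu^{-\frac12}\mathcal E\mathcal H.\tag{3.8}$$

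*Proof.* We may assume $t_*<\infty$, so that $\mathcal H<\infty$. Regard $-\nabla_v\cdot(Eh)$ as a source, with $\|Eh\|_{H^{-1/6}_m}\lesssim\|E\|_{L^{18}}\mathcal H$. Duhamel's formula, (3.3) and Young's inequality in time gain $T_k^{1/2}=T^{1/2}|k|^{-1/3}$ on each nonzero mode. Thus
$$\|e^{\gamma t}h_{\ne}\|_{L^2H^{1/6}_m}\lesssim T^{\frac12}B.\tag{3.9}$$

Pair the equation with $\langle v\rangle^{2m}h_{\ne}$. The term $E\cdot\nabla_vh_{\ne}$ leaves only a commutator with the weight, and the dissipation absorbs $\nabla_vh_{\neq}$. We obtain
$$\frac d{dt}\|h_{\ne}\|_m^2\lesssim\nu\|h_{\ne}\|_m^2+\nu^{-1}\|G-Eh_0\|_m^2+\big(\|f^1+f^2\|_m+\|E\|_{L^{18}}\|h_{\ne}\|_{H^{1/6}_m}\big)\|h_{\ne}\|_m.$$
Multiply by $e^{2\gamma t}$ and integrate. By (3.9) and $T^{1/2}\mathcal E\le1$, the second inequality in (3.8) follows.

Pairing instead with $\langle v\rangle^{2m}h$ and using Gronwall's inequality gives
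$$\sup_{t\le t_\nu}\|h\|_m^2\lesssim\|h_{\rm in}\|_m^2+\mathcal F^2+\mathcal F\mathcal H+T^{\frac12}\mathcal E(B+\mathcal H)\mathcal H.$$
Here $T^{1/2}\nu^{-1/2}\mathcal E^2\le c_0^2$.

For $t\ge t_\nu$ we have $\|h_{\ne}\|_m\lesssim e^{-\gamma t_\nu}B$. The zero mode solves $\mathcal Lh_0=(f^1+f^2)_0+\nabla_v\cdot(G-Eh)_0$. Cut its sources into time intervals of length $T$, apply the energy estimate on each, and propagate by (3.3). This yields
$$\|h_0(t)\|_m\lesssim\|h_0(t_\nu)\|_m+\mathcal F+\nu^{-\frac12}e^{-\gamma t_\nu}\mathcal E\mathcal H.$$
For small $c_0$ and $\nu$, all terms containing $\mathcal H$ are absorbed. ∎

Suppose now that $\mathcal Lg+E\cdot\nabla_v(\mu+g)=0$ for a given mean-zero field $E$ as above. Apply the proposition to $g-\mathcal M[E]$, with $G=-E\mathcal M[E]$. By (3.5),
$$\begin{aligned}\sup_t\|g\|_m&\lesssim\|g_{\rm in}\|_m+\mathcal E+\nu^{-\frac12}\mathcal E^2,\\ \sup_te^{\gamma t}\|g_{\ne}\|_m&\lesssim\|g_{{\rm in},\ne}\|_m+\mathcal E+\nu^{-\frac12}\mathcal E\big(\mathcal E+\sup_t\|g\|_m\big).\end{aligned}\tag{3.10}$$

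## 4. Stability estimates in Sobolev spaces

We first truncate the field in (1.2) to $|k|\le N$. The truncated problem is locally well posed in $L^2_m$, and its solution continues while this norm is finite. Truncation only replaces $K_k$ and $E_k$ by zero for $|k|>N$. All estimates below are uniform in $N$, which we omit from the notation.

### 4.1. Reformulation

Let $\Pi_\lambda$, $\lambda=1,2,4,\dots$, be Littlewood–Paley projections in $v$, with symbols supported in $|\eta|\le2\lambda$. Define
$$\phi_k=\sum_{\lambda\langle k\rangle^2\le T}\Pi_\lambda g_{{\rm in},k},\qquad b_k=\sum_{\lambda\langle k\rangle^2\le T}\lambda^{\frac12}\|\Pi_\lambda g_{{\rm in},k}\|_m,\qquad r_{\rm in}=g_{\rm in}-\phi.$$
Let $\beta=\|\langle k\rangle b_k\|_{\ell^2}$, and let $\beta_{\ne}$ be the same norm over $k\ne0$.

Denote the left side of (1.3) by $\epsilon$. Cauchy–Schwarz in $\lambda$ gives $\beta\lesssim T^{1/2-s_*}\epsilon$, with an extra factor $(\ln T)^{1/2}$ if $s=\frac12$. The same computation without derivatives gives $\beta_{\ne}\lesssim T^{1/2}\|g_{{\rm in},\ne}\|_m$. The remaining frequencies satisfy $\langle k\rangle^{2s_*}\lambda^s\ge T^{s_*}$, so $\|r_{\rm in}\|_m\lesssim\gamma^{s_*}\epsilon$. With $\varepsilon_{\ne}=\|r_{{\rm in},\ne}\|_m+\gamma^{1/2}\beta_{\ne}$, we conclude that
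$$T\beta\lesssim\epsilon_0,\qquad\|r_{\rm in}\|_m+\varepsilon_{\ne}\lesssim\epsilon_0\nu^{\frac12},\qquad\varepsilon_{\ne}\lesssim\|g_{{\rm in},\ne}\|_m.\tag{4.1}$$

Let $g^a=S(t)\phi+\mathcal M[E^a]$ be the linearized solution, where $E^a=(1+R*)E[S(t)\phi]$. Put $r=g-g^a$, $E^b=E-E^a$ and $Q=E\cdot\nabla_vg^a$. Then
$$\mathcal Lr+E^b\cdot\nabla_v\mu+E\cdot\nabla_vr=-Q.\tag{4.2}$$

By (3.1), the density generated by $\Pi_\lambda g_{{\rm in},l}$, $\lambda\le T$, is supported in $t\lesssim\lambda/|l|$. Lemmas 3.3 and 3.2 and Cauchy–Schwarz therefore give
$$\|e^{\gamma t}E^a_l\|_{L^1}+\|t^{\frac12}e^{\gamma t}E^a_l\|_{L^2}\lesssim|l|^{-2}b_l,\qquad\|e^{\gamma t}E^a\|_{L^2H^{3/2}}\lesssim\|\phi_{\ne}\|_m\le\beta_{\ne}.\tag{4.3}$$
In particular, $\|e^{\gamma t}E^a\|_{L^1L^\infty}\lesssim\beta_{\ne}$.

On an interval $[0,t_*)$, set
$$\mathcal R=\sup_t\|r\|_m,\qquad\mathcal E_b=\|e^{\gamma t}E^b\|_{L^2H^{7/6}},\qquad\mathcal E=\|e^{\gamma t}E\|_{L^2H^{4/3}}.$$
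We impose the bootstrap hypotheses
$$\mathcal R+\mathcal E_b\le\epsilon_0^{1/2}\nu^{1/2},\qquad\mathcal E\le\epsilon_0^{1/2}\gamma.\tag{4.4}$$
By (3.3), (3.5) and (4.3), $\|\nabla_vg^a(t)\|_{H^1_m}\lesssim\beta$ for $t\ge t_\nu$. Hence
$$T^{\frac12}\|1_{t>t_\nu}e^{\gamma t}Q\|_{L^2L^2_m}\lesssim T^{\frac12}\beta(\mathcal E_b+\beta_{\ne})\lesssim\epsilon_0(\mathcal E_b+\varepsilon_{\ne}).\tag{4.5}$$

### 4.2. Interaction with the linear solution

**Lemma 4.1.** *Let $\mathcal Lu=-1_{t\le t_\nu}Q$ and $u(0)=0$. Then*
$$\sup_t\big(\|u\|_{H^{1/3}_m}+\gamma\|\nabla_vu\|_m+e^{\gamma t}\|u_{\ne}\|_m\big)+\|e^{\gamma t}\rho[u]\|_{L^2H^{1/2}}\lesssim T\beta(\mathcal E_b+\varepsilon_{\ne}).$$

*Proof.* After $t_\nu$, the function $u$ evolves by $S$. By Lemmas 3.1 and 3.3, it suffices to consider $t\le t_\nu$.

The mode $g^a_{k'}$ is a superposition of packets $1_{t\ge t_0}S_{k'}(t-t_0)\varphi$, with $\hat\varphi$ supported in $|\eta|\le2\lambda$. They come from the dyadic pieces of $\phi_{k'}$ and of $E^a_{k'}(t_0)\cdot\nabla_v\mu\,dt_0$. Call $\lambda^{1/2}\langle\gamma\lambda\rangle^2\|\varphi\|_m$ the amplitude of a packet. By (4.3), the total amplitude in the mode $k'$ is $O(b_{k'})$.

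Fix a packet and a mode $l\ne0$, and put $k=l+k'$. Their contribution to $-\hat u_k(t,\eta)$ is
$$\int_{t_0}^tE_l(\tau)\cdot i\zeta\,\hat\varphi(\zeta^*)e^{-\mathsf q}d\tau,\qquad\mathsf q=\mathsf q_k(t-\tau,\eta)+\mathsf q_{k'}(\tau-t_0,\zeta),$$
where
$$\zeta=e^{-\nu(t-\tau)}\eta+k\theta(t-\tau),\qquad\zeta^*=e^{-\nu(t-t_0)}\eta+k\theta(t-t_0)-l\theta(\tau-t_0).$$
As in (3.2), $|\partial_\eta^\alpha e^{-\mathsf q}|\lesssim e^{-\mathsf q/2}$. On the support we have $|\zeta|\lesssim\lambda+|k'|(\tau-t_0)$ and $|\eta|\lesssim|\zeta|+|k|(t-\tau)$. Thus (3.2) gives
$$\begin{aligned}\langle\zeta\rangle e^{-\mathsf q/8}&\lesssim\lambda+\langle k'\rangle^{\frac23}\min\{T,(T\tau)^{\frac12}\},\\ \gamma\langle\eta\rangle e^{-\mathsf q/8}&\lesssim\langle\gamma\lambda\rangle\big(\langle k\rangle^{\frac13}+\langle k'\rangle^{\frac13}\big),\end{aligned}\tag{4.6}$$
and $e^{\gamma(t-\tau)}e^{-\mathsf q/8}\lesssim1$ if $k\ne0$.

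For fixed $(t,\eta)$, the times $\tau$ with $|\zeta^*|\le2\lambda$ form a set of measure $O(\lambda/|l|)$. Minkowski's inequality and Cauchy–Schwarz give, for any function $y(\tau)$ and $|\alpha|\le m$,
$$\Big\|\int_{t_0}^t|y(\tau)||\partial^\alpha\hat\varphi(\zeta^*)|d\tau\Big\|_{L^2_\eta}\lesssim\|\varphi\|_m\min\big\{\|y\|_{L^1},(\lambda/|l|)^{\frac12}\|y\|_{L^2}\big\}.\tag{4.7}$$
Now take $\eta=0$, $\alpha=0$ and $k\ne0$. As $t$ varies, $\zeta^*$ moves along a line with speed comparable to $|k|$. By the trace theorem, (4.7) then holds in $L^2_t$ with an extra factor $|k|^{-1/2}$.

For $E^b_l$, bound the first line of (4.6) by $\lambda+T\langle k'\rangle^{2/3}$ and use the $L^2$ alternative in (4.7). For $E^a_l$, use the $L^1$ alternative on the term $\lambda$ and the $L^2$ alternative on the term $(T\tau)^{1/2}$, and then use (4.3). Summing over packets, we find that the pair $(l,k')$ contributes at most
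$$CT\,x_l\langle k'\rangle^{\frac23}b_{k'},\qquad x_l=|l|^{-\frac12}\|e^{\gamma t}E^b_l\|_{L^2}+\gamma^{\frac12}|l|^{-2}b_l,$$
to $\|u_k\|_m$. For $k\ne0$, the same bound holds for $e^{\gamma t}\|u_k\|_m$ and for $|k|^{1/2}\|e^{\gamma t}\rho[u]_k\|_{L^2}$. For $\gamma\|\nabla_vu_k\|_m$, it holds with the extra factor $\langle k\rangle^{1/3}+\langle k'\rangle^{1/3}$.

Finally, $\|\langle l\rangle^{5/3}x_l\|_{\ell^2}\lesssim\mathcal E_b+\varepsilon_{\ne}$. We sum using $H^{5/3}\cdot H^{1/3}\subset H^{1/3}$ and $\ell^1*\ell^2\subset\ell^2$. ∎

### 4.3. Proof of Theorem 1.1

*Estimates of the density.* By (4.2), $\rho[r]=(1+R*)(\rho[u]+\rho[\tilde r])$, where
$$\mathcal L\tilde r=-1_{t>t_\nu}Q-\nabla_v\cdot(Er),\qquad\tilde r(0)=r_{\rm in}.$$
Apply Lemma 3.3 with $\sigma=\frac16$, placing $E^br$ in $L^2H^{-1/3}_m$ and $E^ar$ in $L^1L^2_m$. By (4.5), Lemma 4.1 and $T\beta_{\ne}\le\nu^{-1/2}\varepsilon_{\ne}$,
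$$\mathcal E_b\lesssim\varepsilon_{\ne}+(\epsilon_0+\nu^{-\frac12}\mathcal R)(\mathcal E_b+\varepsilon_{\ne}).$$
Thus $\mathcal E_b\lesssim\varepsilon_{\ne}$. Next take $\sigma=\frac13$ and place $Er$ in $L^2H^{-1/6}_m$. This gives
$$\mathcal E\lesssim\|\phi_{\ne}\|_m+\varepsilon_{\ne}+\nu^{-\frac12}\mathcal R\mathcal E,\qquad\text{so}\qquad\mathcal E\lesssim\min\{\epsilon_0\gamma,\|g_{{\rm in},\ne}\|_m\}.\tag{4.8}$$

*Estimates of the distribution.* Put $z=u+\mathcal M[E^b]$. By Lemma 4.1 and (3.5),
$$\|z\|_{H^{1/3}_m}+\gamma\|\nabla_vz\|_m+e^{\gamma t}\|z_{\ne}\|_m\lesssim\varepsilon_{\ne}.$$
The function $h=r-z$ solves
$$\mathcal Lh+E\cdot\nabla_vh=-E^a\cdot\nabla_vz-1_{t>t_\nu}Q-\nabla_v\cdot(E^bz).$$
Take these three sources as $f^1$, $f^2$ and $\nabla_v\cdot G$ in Proposition 3.4. Then
$$\mathcal F\lesssim(T\beta+\epsilon_0+\nu^{-\frac12}\mathcal E_b)\varepsilon_{\ne}\lesssim\varepsilon_{\ne}.$$
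Consequently $\mathcal R\lesssim\|r_{\rm in}\|_m+\varepsilon_{\ne}\lesssim\epsilon_0\nu^{1/2}$. For small $\epsilon_0$, we have improved (4.4) by a factor of two. Hence the truncated solution is global and satisfies all these bounds.

The second inequality in (3.8), with (4.8), gives $e^{\gamma t}\|h_{\ne}\|_m\lesssim\|g_{{\rm in},\ne}\|_m$. The required bounds on $g^a$ follow from Lemma 3.1 and (4.3). Adding $g^a$, $z$ and $h$ proves the estimates of the theorem.

*Removal of the truncation.* The fields are bounded in $L^2H^{4/3}$. By the continuity equation, their time derivatives are bounded in $L^\infty L^2$. Along a subsequence, the fields converge strongly in $L^2_{\rm loc}$ and the distributions converge weakly-$*$ in $L^\infty L^2_m$. The limit solves (1.2) and satisfies the same estimates. ∎

## 5. Stability estimates in Lebesgue spaces

In this section $n=1$.

### 5.1. Reformulation

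For a given $E\in L^2_{\rm loc}L^\infty_x$, let $P_{\tau,t}=P^E_{\tau,t}$ be the propagator of $\mathcal Lf+E\partial_vf=0$. It transports measures by the process
$$dX=V\,dt,\qquad dV=(E(t,X)-\nu V)\,dt+\sqrt{2\nu}\,dB.\tag{5.1}$$
Suppose $\varkappa=\nu^{-1/2}\|E-E'\|_{L^2(\tau,t;L^\infty)}\le1$. By Girsanov's theorem [8, §3.5], the path law for $E$ has a density with respect to that for $E'$, with second moment at most $e^{\varkappa^2/2}$. For any path functional $\mathsf F$ and any starting point, it follows that
$$|\mathbb E^E\mathsf F-\mathbb E^{E'}\mathsf F|\le\varkappa\,(\mathbb E^{E'}|\mathsf F|^2)^{\frac12}.\tag{5.2}$$

Put $g^E(t)=P_{0,t}(\mu+g_{\rm in})-\mu$. A mild solution of (1.2) is a function $g^E$ with $E=E[g^E]$. Equivalently, $E$ is a fixed point of
$$\mathcal TE=(1+R*)\big(E[g^E]-K*E\big).$$
By (5.2), Lemma 3.2 and $\|E[f]\|_{L^\infty}\lesssim\|f\|_{L^1}$,
$$\|(\mathcal TE-\mathcal TE')(t)\|_{L^\infty}\le C(\nu,t,g_{\rm in})\|E-E'\|_{L^2(0,t;L^\infty)}.$$
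Therefore $\mathcal T$ has a unique fixed point, and the iterates $\mathcal T^j0$ converge to it in $L^2_{\rm loc}L^\infty$. To bound the solution, it suffices to find a closed $\mathcal T$-invariant set containing $0$.

We also need a smoothing estimate. For $T\le\tau\le t_\nu$, the Gaussian formula bounds the free transition density on $\mathbb T\times\mathbb R$ by
$$C(\nu\tau)^{-\frac12}\exp\big(-c|v'-e^{-\nu\tau}v|^2/(\nu\tau)\big).\tag{5.3}$$
Indeed, the variance of $X$ given $V$ is at least $c\nu\tau^3\ge c$.

Let $\mathsf F=\langle V_\tau\rangle^5\varphi(X_\tau,V_\tau)$ with $\|\varphi\|_{L^2}=1$. As a function of the starting point, $\langle v\rangle^{-5}(\mathbb E^0|\mathsf F|^2)^{1/2}$ is $O(1)$ in $L^2$ and $O((\nu\tau)^{-1/4})$ in $L^\infty$. Interpolation and (5.2) with $E'=0$ give, for $1\le p\le2$ and $\varkappa\le1$,
$$\|S(\tau)f\|_5+\varkappa^{-1}\|(P_{t,t+\tau}-S(\tau))f\|_5\lesssim(\nu\tau)^{\frac14-\frac1{2p}}\|f\|_{L^p_5}.\tag{5.4}$$

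### 5.2. The case $1\le p<2$

Put $\varepsilon=\gamma^{\frac12-\frac1p}\|g_{\rm in}\|_{L^p_5}\le\epsilon_0\nu^{1/2}$, and define $\varepsilon_{\ne}$ in the same way from $g_{{\rm in},\ne}$. Consider the fields with
$$\mathcal E:=\|e^{\gamma t}E\|_{L^2L^\infty}\le C_1\varepsilon_{\ne}.$$
Let $\varkappa=\nu^{-1/2}\mathcal E$, which is small, and let $f=P_{0,t}g_{\rm in}$.

For mean-zero $\psi$, take $\mathsf F=\int_0^T\psi(t,X_t)dt$. The function $(\mathbb E^0|\mathsf F|^2)^{1/2}$ is at most $T^{1/2}\|\psi\|_{L^2L^\infty}$. Its $L^2_{x,v}$ norm is $O(\|\psi\|_{L^2_{t,x}})$, by Plancherel's theorem for each fixed noise path. Its $L^{p'}$ norm is therefore $O(T^{\frac1p-\frac12}\|\psi\|_{L^2L^\infty})$.

Under the free law, $g_{{\rm in},0}$ generates no density fluctuation. Thus (5.2), duality and (5.4) give
$$\|E[f]\|_{L^2(0,T;L^\infty)}+\|f(T)_{\ne}\|_5\lesssim\varepsilon_{\ne}+\varkappa\varepsilon,\qquad\|f(T)\|_5\lesssim\varepsilon.$$

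The function $\tilde g=g^E-1_{t<T}f$ solves $\mathcal L\tilde g+E\partial_v(\mu+\tilde g)=0$ away from $t=T$. It starts from zero and jumps by $f(T)$ at time $T$. Applying (3.10) before and after the jump gives
$$\sup_t\|\tilde g\|_5\lesssim\varepsilon+\mathcal E,\qquad\sup_te^{\gamma t}\|\tilde g_{\ne}\|_5\lesssim\varepsilon_{\ne}+\mathcal E.$$
Apply Lemma 3.3 with $\sigma=\frac12$ to the jump and to the source $-\partial_v(E\tilde g)$. Since $\sum_k\|e^{\gamma t}R_k\|_{L^1}\lesssim1$, we obtain
$$\|e^{\gamma t}\mathcal TE\|_{L^2L^\infty}\le C_0\varepsilon_{\ne}+C\nu^{-\frac12}(\varepsilon+\mathcal E)\mathcal E.$$
The set is invariant if $C_1=2C_0$ and $\epsilon_0$ is small. This proves Theorem 1.2(ii).

### 5.3. Localization in phase velocity

From now on $2\le p<\infty$, and we assume only that
$$\varepsilon:=\|\langle v\rangle^6g_{\rm in}\|_{L^p_vL^2_x}\le\epsilon_0p^{-3}\gamma^{1+\frac1p}.$$
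After reducing $\epsilon_0$, this covers $p=\infty$ as well: take $p=|\ln\nu|$ and use Hölder's inequality.

Let $v_j=j\gamma$ and $I_j=[v_j,v_{j+1})$. Define
$$\|f\|_{q;m}=\big\|\langle v_j\rangle^m\|f\|_{L^2(\mathbb T\times I_j)}\big\|_{\ell^q_j}\lesssim\gamma^{\frac12-\frac1q}\|\langle v\rangle^mf\|_{L^q_vL^2_x}\qquad(q\ge2).$$
For mean-zero $u(t,x)$, let $\tilde u_k(\omega)$ be the Fourier transform of $u_k$ in time. Fields are extended by zero to $t<0$. Put $\Omega_{k,l}=\{\omega:-\omega/k\in I_l\}$ and
$$[u]_{k,l}=\|\tilde u_k\|_{L^2(\Omega_{k,l})},\qquad[u]^\sigma_l=\Big(\sum_k|k|^{2\sigma}[u]_{k,l}^2\Big)^{\frac12},\qquad\|u\|_{Y^\sigma_q}=\|[u]^\sigma_l\|_{\ell^q_l}.$$
Then $Y_2^\sigma=L^2_t\dot H^\sigma_x$, and $Y_q^\sigma$ is dual to $Y_{q'}^{-\sigma}$. Set $\mathcal E_q=\|e^{\gamma t}E\|_{Y_q^{3/5}}$. By Lemma 3.2, $1+R*$ is bounded in these norms.

We use M. Riesz's theorem in the following form: for $q\ge2$, convolution with $1_{j\ne0}/j$ has norm $O(q)$ on $\ell^q(\mathbb Z)$ [14].

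For $\psi=e^{\gamma t}\chi$, let $\Psi$ be given by (3.6), and define
$$H_l(t)=\langle\gamma v_l\rangle^{-1}\Big\|\sup_{v\in I_l}\big(|\partial_x\Psi|+\gamma|\partial_v\Psi|\big)(t,\cdot,v)\Big\|_{L^2_x}.$$

**Lemma 5.1.** *For $2\le q<\infty$,*
$$\|e^{\gamma t}E[S(t)g_{\rm in}]\|_{Y^{3/5}_q}\lesssim q\|g_{{\rm in},\ne}\|_{q;2},\qquad\big\|\|e^{-\gamma t}H_l\|_{L^2_t}\big\|_{\ell^{q'}_l}\lesssim qT\|\chi\|_{Y^{2/5}_{q'}}.$$

*Proof.* Put
$$M_k(\omega,v)=\int_0^\infty e^{(\gamma+i\omega)\tau+ikv\theta(\tau)}D_k(\tau)d\tau.$$
Factor $e^{i(\omega+kv)\tau}$ out of the integrand of $\partial_v^dM_k$. For $d,r\le2$, the $r$-th derivative in $\tau$ of the remaining amplitude is
$$O\big((|k|T_k)^d\langle\gamma v\rangle^rT_k^{-r}e^{-\tau/T_k}\big).$$
This uses $|\theta'-1|\le\nu\tau$ and $\nu|k|T_k^2\le\gamma$. Integrating by parts once or twice gives
$$|(\gamma\partial_v)^dM_k|\lesssim\frac{\langle\gamma v\rangle|k|^{d/3}T_k}{\langle T_k(\omega+kv)\rangle},\qquad\Big|M_k-\frac i{\omega+kv}\Big|\lesssim\frac{\langle\gamma v\rangle^2}{T_k|\omega+kv|^2}.\tag{5.5}$$

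The time transform of $e^{\gamma t}\rho[S(t)g_{\rm in}]_k$ is $\int\overline{M_k}\,g_{{\rm in},k}\,dv$. For $\omega\in\Omega_{k,l}$, the cells $I_j$ with $|j-l|\le1$ are handled by Lemma 3.3. On the other cells, (5.5) gives
$$M_k=\frac i{k\gamma(j-l)}+O\Big(\frac{\langle\gamma v_j\rangle^2}{|k|\gamma|j-l|^2}\Big).$$
Since $|\Omega_{k,l}|=|k|\gamma$, Riesz's theorem yields
$$\big\|[e^{\gamma t}\rho[S(t)g_{\rm in}]]_{k,l}\big\|_{\ell^q_l}\lesssim q|k|^{-\frac12}\|g_{{\rm in},\ne}\|_{q;2}.$$
The first claim follows from Minkowski's inequality and $\sum|k|^{-9/5}<\infty$.

The time transform of $e^{-\gamma t}\Psi_k$ is $\tilde\chi_kM_k$. By (5.5), for $d\le2$,
$$\|e^{-\gamma t}(\gamma\partial_v)^d\Psi_k\|^2_{L^2(\mathbb R\times I_l)}\lesssim\langle\gamma v_l\rangle^2|k|^{\frac{2d}3}\frac{T_k}{|k|}\sum_j\frac{[\chi]_{k,j}^2}{\langle l-j\rangle^2}.$$
For $f=\sum f_k(v)e^{ikx}$, the rescaled embedding $H^{2/3}\subset L^\infty$ and interpolation give
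$$\int\sup_{I_l}|f|^2dx\lesssim T\sum_k|k|^{\frac49}\big(\|f_k\|^2_{L^2(I_l)}+|k|^{-\frac23}\|\gamma f_k'\|^2_{L^2(I_l)}\big).$$
Apply this to $\partial_x\Psi$ and $\gamma\partial_v\Psi$. The resulting power of $|k|$ is at most $\frac49+2-\frac53=\frac79<\frac45$. Hence
$$\|e^{-\gamma t}H_l\|_{L^2}^2\lesssim T^2\sum_j\langle l-j\rangle^{-2}\big([\chi]_j^{2/5}\big)^2.$$
Raise this to the power $q'/2\le1$, sum in $l$, and use $\sum\langle j\rangle^{-q'}\lesssim q$. ∎

We shall show that the set of fields with
$$\mathcal E_q\le C_1q\|g_{{\rm in},\ne}\|_{q;2}\qquad\text{for }q=2\text{ and }q=p\tag{5.6}$$
is invariant under $\mathcal T$. On this set,
$$\|e^{\gamma t}E\|_{L^2L^\infty}\lesssim\mathcal E_2\lesssim\varepsilon\le\epsilon_0\gamma,\qquad p\,\mathcal E_p\lesssim\epsilon_0p^{-1}\nu^{\frac12}.\tag{5.7}$$
In particular, $\int_0^\infty\|E\|_{L^\infty}dt\le1$.

The set is closed under convergence in $L^2_{\rm loc}L^\infty$, by weak lower semicontinuity. Truncation in $k$ does not increase $\mathcal E_q$. By (5.2), we may therefore assume that $E$ is a trigonometric polynomial in $x$.

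Then (5.1) generates a flow of homeomorphisms $\Phi_{\tau,t}$ with Jacobian $e^{-\nu(t-\tau)}$, and
$$P_{\tau,t}f=e^{\nu(t-\tau)}\mathbb E\,f\circ\Phi_{\tau,t}^{-1}.$$
For a particle starting from $(x,v)$ at time $\tau$, write $V=U+W$, where
$$U_t=e^{-\nu(t-\tau)}v+\xi_t,\quad\xi_t=\sqrt{2\nu}\int_\tau^te^{-\nu(t-r)}dB_r,\quad W_t=\int_\tau^te^{-\nu(t-r)}E(r,X_r)dr.$$
Put $\xi^*=\sup_{[\tau,\tau+T]}|\xi|$ and $\Gamma_j=\langle\gamma v_j\rangle+T\xi^*$. Every moment of $T\xi^*$ is bounded uniformly in $\nu$.

### 5.4. Estimates of the trajectories and the distribution

For $t\geq0$ define
$$A_{k,j}(t)=\int_0^te^{-(2\gamma|k|+ikv_j)(t-r)}E_k(r)dr,\qquad a_j=\sum_k|A_{k,j}|,\qquad\bar a_j=\sum_k|k||A_{k,j}|,$$
and extend these functions by zero to $t<0$. For $0\le t-\tau\le T$, put
$$\alpha_j(\tau,t)=a_j(\tau)+a_j(t)+\gamma\int_\tau^t\bar a_j.$$

**Lemma 5.2.** *For $q=2,p$,*
$$\big\|\|e^{\gamma t}\bar a_j\|_{L^2_t}\big\|_{\ell^q_j}\lesssim T\mathcal E_q,\qquad\|\alpha_j(\tau,t)\|_{\ell^q_j}\lesssim qT^{\frac12}e^{-\gamma t}\mathcal E_q.\tag{5.8}$$
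*Every particle starting in $\mathbb T\times I_j$ at time $\tau$ satisfies, for $t\le\tau+T$,*
$$|W_t|\lesssim\Gamma_j\alpha_j(\tau,t),\qquad|U_t-v_j|+|V_t-v_j|\lesssim\gamma\Gamma_j.\tag{5.9}$$

*Proof.* The function $e^{\gamma t}A_{k,j}$ is obtained from $e^{\gamma t}E_k$ by the multiplier
$$\frac1{(2|k|-1)\gamma+i(\omega+kv_j)}=\frac{1_{j\ne l}}{ik\gamma(j-l)}+O\Big(\frac1{|k|\gamma\langle j-l\rangle^2}\Big),\qquad\omega\in\Omega_{k,l}.$$
Plancherel's theorem and $\sum|k|^{-6/5}<\infty$ give
$$\|e^{\gamma t}\bar a_j\|_{L^2}^2\lesssim T^2\sum_l\langle j-l\rangle^{-2}\big([e^{\gamma t}E]^{3/5}_l\big)^2.$$
This implies the first bound in (5.8). For fixed $t$, Fourier inversion and Riesz's theorem give
$$\|e^{\gamma t}A_{k,j}(t)\|_{\ell^q_j}\lesssim qT^{\frac12}|k|^{-\frac12-\frac35}\mathcal E_q.$$
This is summable in $k$, and the second bound follows. By (5.7), we may now assume $\alpha_j(\tau,t)\le\frac14\gamma e^{-\gamma t}$.

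Clearly $|U_t-v_j|\le\gamma+\nu T|v|+\xi^*\lesssim\gamma\Gamma_j$. Along the trajectory,
$$\frac d{dt}\sum_kA_{k,j}e^{ikX_t}=E(t,X_t)+\sum_k\big(ik(V_t-v_j)-2\gamma|k|\big)A_{k,j}e^{ikX_t}.$$
Substituting this for $E$ in the definition of $W$ and integrating by parts, we get
$$|W_t|\le a_j(\tau)+a_j(t)+\int_\tau^t(|W_r|+C\gamma\Gamma_j)\bar a_j(r)dr.$$
Since $\int_\tau^{\tau+T}\bar a_j\le\frac14$, it follows first that $\sup|W|\lesssim\gamma\Gamma_j$. Inserting this on the right proves (5.9). ∎

**Lemma 5.3.** *The function $g=g^E$ satisfies*
$$\sup_t\|g\|_5\lesssim\|g_{\rm in}\|_5,\qquad\sup_{t\le t_\nu}\|g\|_{L^p_7}\lesssim p^2\|g_{\rm in}\|_{L^p_7},\qquad\sup_t\|g\|_{\infty;5}\lesssim\epsilon_0p^{-1}\nu^{\frac12}.$$

*Proof.* We have $|W|\le1$, and $\xi_t$ has bounded moments. The flow formula therefore shows that $P_{\tau,t}$ is bounded on $L^q_7$ for $t-\tau\le2t_\nu$, uniformly in $q$. By Proposition 3.4, it is bounded on $L^2_5$ for all times.

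Since $S(t-\tau)\mu=\mu$,
$$P_{\tau,t}\mu-\mu=e^{\nu(t-\tau)}\mathbb E\big[\mu(v)-\mu(v+e^{\nu(t-\tau)}W_t)\big]\circ\Phi_{\tau,t}^{-1}.$$
For $t-\tau\le T$ and $q=2,p$, Lemma 5.2 gives
$$\|P_{\tau,t}\mu-\mu\|_{L^q_7}\lesssim\gamma^{\frac1q}\|\alpha_j(\tau,t)\|_{\ell^q}\lesssim q\gamma^{\frac1q-\frac12}e^{-\gamma t}\mathcal E_q.$$
Telescope $P_{0,t}\mu-\mu$ over intervals of length $T$ and use (5.6). This proves the first two claims. By Hölder's inequality, it also gives $\|P_{0,t}\mu-\mu\|_{\infty;5}\lesssim p\mathcal E_p$ for $t\le2t_\nu$.

Next consider $P_{0,t}g_{\rm in}$ for $t\le2t_\nu$. Let $\xi_i^*$ denote the variable $\xi^*$ of the interval $[iT,(i+1)T]$. Summing (5.9) over these intervals gives, for a particle starting at time zero,
$$|W_t|\le\gamma\langle v\rangle\Xi,\qquad\Xi=C\sum_ie^{-i}\big(1+|\xi_{iT}|+T\xi_i^*\big).$$
The variable $\Xi$ has bounded moments. Jensen's inequality gives
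$$\|P_{0,t}g_{\rm in}\|^2_{L^2(\mathbb T\times I_j)}\lesssim\mathbb E\iint|g_{\rm in}|^21_{V_t\in I_j}.$$
If $V_t\in I_j$, then $\langle v_j\rangle\lesssim\langle v\rangle\langle\xi_t\rangle$. For fixed noise and dyadic $N$, the contributing velocities with $\langle v\rangle\approx N$ lie in $O(N\Xi)$ cells. Consequently,
$$\|P_{0,t}g_{\rm in}\|_{\infty;5}^2\lesssim\sum_NN^{10+1-12}\|g_{\rm in}\|_{\infty;6}^2\lesssim\big(\gamma^{\frac12-\frac1p}\varepsilon\big)^2.$$

For $t\ge2t_\nu$, apply (5.4) on $[t-t_\nu,t]$ to $\mu+g(t-t_\nu)$. On this interval, $\varkappa\lesssim\nu^{-1/2}e^{-\gamma t_\nu}\mathcal E_2\lesssim\gamma^{1/2}\varepsilon$. Thus $g(t)$ differs from $S(t_\nu)g(t-t_\nu)$ by $O(\gamma^{1/2}\varepsilon)$ in $L^2_5$. By (5.3), $S(t_\nu)$ maps $L^2_5$ to $L^\infty_5$. Hence $\|g(t)\|_{\infty;5}\lesssim\gamma^{1/2}\varepsilon$, which completes the third claim. ∎

### 5.5. Contributions from the nonlinearity

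**Proposition 5.4.** *Let $\mathcal Lh=-\partial_v(Eg)$ and $h(0)=0$, where $g=g^E$. Then, for $q=2,p$,*
$$\|e^{\gamma t}E[h]\|_{Y^{3/5}_q}\lesssim\epsilon_0\mathcal E_q.$$

*Proof.* Let $\chi$ be a mean-zero trigonometric polynomial with coefficients in $C_c^\infty(\mathbb R_t)$ and $\|\chi\|_{Y^{2/5}_{q'}}\le1$. Put $\psi=e^{\gamma t}\chi$. By (3.7) and duality, we must estimate $\mathcal N(0,\infty)$, where
$$\mathcal N(\tau,\tau')=\int_\tau^{\tau'}\!\!\iint gE\,\partial_v\Psi.$$
Fix $\tau<\tau'\le\tau+T$. On this interval, write $g(t)=P_{\tau,t}g(\tau)+(P_{\tau,t}\mu-\mu)$.

*Step 1: the frozen-velocity identity.* Apply Itô's formula to
$$\Theta_t=\Psi(t,X_t,V_t)-\Psi(t,X_t,U_t).$$
The two terms $\psi(t,X_t)$ cancel, because $\psi$ is independent of $v$. For a particle released at a time $r\in[\tau,\tau']$ with $W_r=0$, we obtain
$$\mathbb E\int_r^{\tau'}E\,\partial_v\Psi(t,X_t,V_t)dt=\mathbb E\,\Theta_{\tau'}+\mathbb E\int_r^{\tau'}W_t\,\partial_x\Psi(t,X_t,U_t)dt.\tag{5.10}$$

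*Step 2: the transported part.* Integrate (5.10), with $r=\tau$, against $g(\tau)$ on $\mathbb T\times I_j$. Fix the noise. By (5.9), the segment between $U_t$ and $V_t$ lies in the cells $I_l$ with $|l-j|\lesssim\Gamma_j$. For these cells, $\langle\gamma v_l\rangle\lesssim\Gamma_j$.

The flow maps $\mathbb T\times I_j$ into a strip of width $O(\gamma\Gamma_j)$, with Jacobian at least $\frac12$. Therefore
$$\|y(X_t)\|_{L^2(\mathbb T\times I_j)}\lesssim(\gamma\Gamma_j)^{\frac12}\|y\|_{L^2_x}$$
for any function $y$ on $\mathbb T$. Apply this to the supremum in the definition of $H_l$. Together with Cauchy–Schwarz and (5.9), it gives
$$\iint_{\mathbb T\times I_j}|g(\tau)||W_t||\partial_x\Psi(t,X_t,U_t)|\lesssim\gamma^{\frac12}\|g(\tau)\|_{L^2(\mathbb T\times I_j)}\Gamma_j^{\frac52}\alpha_j(\tau,t)\sum_{|l-j|\lesssim\Gamma_j}H_l(t).$$
The term $\Theta_{\tau'}$ obeys the same bound, with $t=\tau'$ and an extra factor $T$. Moreover,
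$$\mathbb E\big[\Gamma_j^{5/2}1_{|l-j|\lesssim\Gamma_j}\big]\lesssim\langle v_j\rangle^5\langle l-j\rangle^{-2}.$$
Hence the transported part of $\mathcal N(\tau,\tau')$ is at most $C\gamma^{1/2}\|g(\tau)\|_{\infty;5}\,\mathcal J(\tau,\tau')$, where
$$\mathcal J(\tau,\tau')=\sum_{j,l}\langle j-l\rangle^{-2}\Big(T\alpha_j(\tau,\tau')H_l(\tau')+\int_\tau^{\tau'}\alpha_j(\tau,t)H_l(t)dt\Big).$$

*Step 3: the Maxwellian part.* Write $\mu(v)=\int(-\mu'(c))1_{v<c}\,dc$. Let $U^c$ be the unforced velocity starting from $c$ at time $\tau$, and set
$$\Omega^c(t,x,u)=e^{\nu(t-\tau)}\big(1_{\Phi_{\tau,t}(\{v<c\})}(x,U^c_t+u)-1_{u<0}\big).$$
Since $S(t-\tau)\mu=\mu$,
$$(P_{\tau,t}\mu-\mu)(x,v)=\int(-\mu'(c))\,\mathbb E\,\Omega^c(t,x,v-U_t^c)\,dc.$$
For each noise path, $\Omega^c(\tau)=0$ and
$$\partial_t\Omega^c+\partial_x\big((U^c+u)\Omega^c\big)+\partial_u\big((E-\nu u)\Omega^c\big)=e^{\nu(t-\tau)}E\,\delta_{u=0}.$$
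Thus $\Omega^c$ is a superposition, with deterministic weights, of particles released with $W=u=0$. Apply (5.10) to each of them. The Maxwellian part of $\mathcal N(\tau,\tau')$ is then the expectation, integrated against $-\mu'(c)\,dc$, of
$$\iint\Omega^c(\tau')\big[\Psi(\tau',x,U^c_{\tau'}+u)-\Psi(\tau',x,U^c_{\tau'})\big]dxdu+\int_\tau^{\tau'}\!\!\iint u\,\Omega^c\,\partial_x\Psi(t,x,U_t^c)\,dxdudt.$$

Let $c\in I_j$. By (5.9), the image of the circle $\{v=c\}$ lies in the strip $|u|\le C\Gamma_j\alpha_j(\tau,t)$. The two half-cylinders outside this strip are connected and avoid that image. The flow preserves the two ends of the cylinder, because $|W|\le1$. It follows that $\Omega^c$ vanishes outside the strip. Since $|\Omega^c|\le2$,
$$\int|u||\Omega^c|\,du\lesssim\Gamma_j^2\alpha_j(\tau,t)^2\lesssim\Gamma_j^2\,pT^{\frac12}\mathcal E_p\,\alpha_j(\tau,t).$$
Also $\int_{I_j}|\mu'|\lesssim\gamma e^{-v_j^2/4}$. Taking expectations as in Step 2, we bound the Maxwellian part by $C\gamma^{1/2}p\mathcal E_p\,\mathcal J(\tau,\tau')$.

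*Step 4: summation in time.* By Lemma 5.3 and (5.7), we have proved
$$|\mathcal N(\tau,\tau')|\lesssim\epsilon_0p^{-1}\gamma^2\mathcal J(\tau,\tau').$$
With $\tau_+=\max\{\tau,0\}$, we average over the position of the interval:
$$\mathcal N(0,\infty)=\gamma\int_{-T}^\infty\mathcal N(\tau_+,\tau+T)\,d\tau.$$
Since $a_j\le\bar a_j$, Fubini's theorem gives
$$\gamma\int_{-T}^\infty\mathcal J(\tau_+,\tau+T)d\tau\lesssim\sum_{j,l}\langle j-l\rangle^{-2}\int_0^\infty\Big(\bar a_j(t)+\bar a_j(t-T)+\gamma\int_{t-T}^t\bar a_j\Big)H_l(t)\,dt.$$
Use Cauchy–Schwarz in $t$ and Hölder's inequality in the cell index. By (5.8) and Lemma 5.1, the right side is $O(qT^2\mathcal E_q)$. As $q\le p$, we obtain $|\mathcal N(0,\infty)|\lesssim\epsilon_0\mathcal E_q$. ∎

*Proof of Theorem 1.2(i).* Duhamel's formula gives $\mathcal TE=(1+R*)\big(E[S(t)g_{\rm in}]+E[h]\big)$. By Lemma 5.1 and Proposition 5.4,
$$\|e^{\gamma t}\mathcal TE\|_{Y^{3/5}_q}\le C_0q\|g_{{\rm in},\ne}\|_{q;2}+C(C_1)\epsilon_0\mathcal E_q,\qquad q=2,p.$$
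Choose $C_1=2C_0$ and then $\epsilon_0$ small. The set (5.6) is invariant, so it contains the field of the solution. The case $q=2$ implies (1.5). Lemma 5.3 gives the bounds on $g$, and (3.10) then gives (1.6). ∎

## 6. Instability estimates

It suffices to prove Theorem 1.3 for $n=1$. Multiplying by a Maxwellian in the remaining velocity variables gives a solution for $n=2,3$.

### 6.1. The background

Let $\mu_\vartheta$ be the centered Gaussian of mass one and variance $\vartheta$. For any constant $\kappa$, the function
$$\bar F(t)=\mu+\kappa w^2(\mu-\mu_{\vartheta(t)}),\qquad\vartheta(t)=1-(1-w^2)e^{-2\nu t},$$
is a homogeneous solution of (1.1). Note that $w^2\le\vartheta(t)\le w^2+2\nu t$. Put
$$J(\vartheta)=\int_0^\infty e^{-w\tau}D_1(\tau)\theta(\tau)e^{-\vartheta\theta(\tau)^2/2}d\tau,$$
$$\mathcal D(t)=1+(1+\kappa w^2)J(1)-\kappa w^2J(\vartheta(t)).$$
For $\tau\le w^{-1}\le T$, we have $D_1(\tau)\approx1$ and $\theta(\tau)\approx\tau$. Hence $J(w^2)\approx w^{-2}$, while $0\le J(1)\lesssim1$. For small $w$, there is therefore $\kappa\approx1$ with $\mathcal D(0)=0$. We fix this value. Since $|J'|\lesssim w^{-4}$,
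$$|\mathcal D(t)|\lesssim\nu tw^{-2}=\Lambda^{-3}wt.\tag{6.1}$$

Take
$$\mu+g_{\rm in}=\bar F(0)+a\,\mu_{w^2}\cos x,\qquad a=\Lambda^{-6}w^2.$$
Since $w\mu_{w^2}\le\mu$, this is nonnegative for small $w$. The perturbation has integral zero. Scaling gives the norm bounds stated in Theorem 1.3, and also
$$\nu^{\frac16-\frac1{3p}}\|g_{{\rm in},\ne}\|_{L^p_m}\approx\Lambda^{\frac1p-\frac12}aw^{-\frac12}\qquad(1\le p\le2).\tag{6.2}$$

### 6.2. Nonlinear estimates and the proof of Theorem 1.3

Let $F$ be the global solution and put $f=F-\bar F$. Its field is bounded, so $\mathcal E=\|e^{-wt/4}E\|_{L^2L^\infty}$ is finite. We have
$$\mathcal Lf+E\partial_vf=-E\partial_v\bar F,\qquad\|\partial_v\bar F\|_{L^1}\lesssim1.$$
The propagator is a contraction on $L^1$. Thus
$$\|f(t)\|_{L^1}\lesssim a+w^{-\frac12}e^{wt/4}\mathcal E.\tag{6.3}$$

Use (3.7) with $\psi=e^{-wt-ix}$ and $G=-E(\bar F+f)$. The term containing $\bar F$ is computed from (3.6) and $E_1=-i\rho[f]_1$. Moving it to the left gives
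$$\int_0^\infty e^{-wt}\mathcal D(t)\rho[f]_1\,dt=\frac a2\int_0^\infty e^{-w\tau}D_1(\tau)e^{-w^2\theta(\tau)^2/2}d\tau+\int_0^\infty\!\!\iint fE\,\partial_v\Psi.$$
The first term on the right is at least $ca/w$. Moreover, $|\partial_v\Psi|\le w^{-2}e^{-wt}$ and $|\rho[f]_1|\le\|E\|_{L^\infty}$. By (6.1) and (6.3),
$$\frac aw\lesssim\Lambda^{-3}w^{-\frac12}\mathcal E+aw^{-\frac52}\mathcal E+w^{-3}\mathcal E^2.$$
Writing $\mathcal E=y\,aw^{-1/2}$, this reads $1\lesssim\Lambda^{-3}y+\Lambda^{-6}y^2$. Therefore $y\gtrsim\Lambda^3$, and (6.2) gives (1.8). ∎
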